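\documentclass[headsepline]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}[theorem]{Algorithm}
\newcommand{\by}{\mathbf y}
\newcommand{\bc}{\mathbf c}

\begin{document}

\title{Prony's Method with Erroneous Samples\\ and the Decoding of Tree Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.}
Prony's method recovers a polynomial with $M$ terms from $2M$ values, but one wrong value can ruin the result. Known polynomial-time algorithms that tolerate $E$ wrong values at unknown positions use on the order of $ME$ samples. We show that $4M+7E$ samples suffice over the rationals, in every polynomial basis that is graded by degree. At least $2M+2E$ are necessary. The method combines the freely chosen sampling functionals of the generalized operator based Prony method with a voting rule based on a valuation.

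The method also applies to triangular systems. This yields explicit tree codes of length $n$, over an alphabet of size $(\log n)^{O(1)}$, that can be decoded from a constant fraction of adversarial errors in deterministic polynomial time. For such alphabets, the best previous decoder corrected about $n^{3/4}$ errors. Over an alphabet of constant size we correct a fraction $\Omega((\log\log n)^{-4})$.

\section{Introduction}

Many problems in signal processing, computer algebra and coding theory ask for the few nonzero terms of an expansion
\begin{equation}\label{model}
f(x)=\sum_{e=0}^{D}c_e\,P_e(x),\qquad \#\{e: c_e\neq0\}\le M,
\end{equation}
where $P_e$ is a polynomial of degree $e$. For $P_e(x)=x^e$, Prony's method finds $f$ from $2M$ values on a geometric progression \cite{BT88}. Suppose now that up to $E$ of the samples are wrong, and that we know neither their positions nor the size of the errors. The classical method then needs $2M$ consecutive correct samples, and few errors suffice to destroy all such blocks.

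Comer, Kaltofen and Pernet \cite{CKP12} used $2M(2E+1)$ samples and a majority decision. Kaltofen and Pernet \cite{KP14} improved on this by searching arithmetic subsequences. They also showed that in characteristic zero $2M+2E$ suitable samples determine $f$, but obtained no efficient decoder for this number. Kaltofen and Yang \cite{KY21} compute a list containing $f$ from $\lfloor\frac43E+2\rfloor M$ samples, and from $\lfloor\frac32E+2\rfloor M$ samples in the Chebyshev basis, see also \cite{AK15}. To our knowledge, no polynomial-time algorithm with $O(M+E)$ samples has been found.

The same difficulty arises for tree codes, which Schulman \cite{Sch96} introduced to protect interactive communication. In a tree code the $j$-th output symbol may depend only on the first $j$ input bits. Tree codes with constant distance and constant alphabet exist \cite{Sch96}, but the existence proof gives no efficient encoder or decoder. A construction of Evans, Klugerman and Schulman, described in \cite{CHS18}, is built from $O(\log n)$ block codes and needs an alphabet of size $n^{O(1)}$. Cohen, Haeupler and Schulman \cite{CHS18} reduced the size to $(\log n)^{O(1)}$ by means of sparse polynomials in the Newton basis. Ben Yaacov, Cohen and Yankovitz \cite{BCY22} made the exponent arbitrarily small, and obtained distance $\Omega((\log\log n)^{-2})$ over a constant alphabet. Decoding these codes is a triangular version of \eqref{model} with errors. Narayanan and Weidner \cite{NW20} gave a randomized polynomial-time decoder for roughly $n^{3/4}$ errors. As far as we know, efficient correction of a constant fraction of errors over a polylogarithmic alphabet has remained open for every explicit construction.
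\smallskip

In this paper we solve both problems by one algorithm. We start from an idea of Stampfer and Plonka \cite{SP19}. The generalized Prony method \cite{PP13} samples $f$ with the functionals $FA^k$, where $F$ is fixed and $A$ is a linear operator. It is observed in \cite{SP19} that these may be replaced by any sufficiently independent functionals $F_k$, at the price of the Hankel structure. Erroneous samples are not considered there. We use this freedom to build functionals that annihilate the terms found so far and, at the same time, avoid the samples found to be suspicious.

Without Hankel structure we need a new way to identify the remaining terms. We read them from the valuations of the numbers $F_k(f)$. Most pairs $F_k,F_{k+1}$ point exactly at one missing term or at one wrong sample, and a credit scheme limits the damage done by the other pairs.
\smallskip

The paper is organized as follows. Section \ref{sec:ex} explains the two ingredients for the monomial basis. Section \ref{sec:method} develops the method for a class of matrices that contains both applications. In Section \ref{sec:interp} we recover \eqref{model} from $4M+7E$ samples (Theorem \ref{th:interp}). Section \ref{sec:tree} contains the tree codes and their decoder (Theorem \ref{th:tree}).

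\section{An introductory example: Prony's method with a wrong sample}\label{sec:ex}

\subsection{Annihilating known terms}

Let $f(x)=\sum_e c_ex^e$ have rational coefficients, let $\omega=1/2$, and let $y_i=f(\omega^i)+\varepsilon_i$, where few of the errors $\varepsilon_i$ are nonzero. Suppose that we have already guessed a set of exponents $J=\{e_1<\dots<e_m\}$. With the partial Prony polynomial $P_J(z)=\prod_{b=1}^m(z-\omega^{e_b})=\sum_{a=0}^mp_az^a$ we form
\begin{equation}\label{filter}
z_k:=\sum_{a=0}^mp_a\,y_{k+a}=\sum_{e\notin J}c_e\,P_J(\omega^e)\,\omega^{ek}+\sum_{a=0}^mp_a\,\varepsilon_{k+a}.
\end{equation}
The terms in $J$ have disappeared, but each error now affects $m+1$ of the numbers $z_k$.

\subsection{Observation 1: Valuations identify terms and errors}

Let $v$ be the $2$-adic valuation, so that $v(\omega)=-1$. When $k$ increases by one, the valuation of the term with exponent $e$ in \eqref{filter} drops by $e$. Further, $v(p_a)=-(e_{a+1}+\dots+e_m)$. Hence the valuation of the contribution of $\varepsilon_{k+a}$, $1\le a\le m$, drops by $e_a$.

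Assume that one and the same contribution has the strictly smallest valuation in $z_k$ and in $z_{k+1}$. Then $v(z_k)-v(z_{k+1})$ identifies it. A value $e\notin J$ is a new exponent of $f$, and a value $e_a\in J$ shows that the sample $y_{k+a}$ is wrong.

\begin{example}
Let $f(x)=x^3+x$ and $J=\{3\}$, and let $\varepsilon_4=2^{-20}$ be the only error. Then $z_k=y_{k+1}-y_k/8$, and for $k=1,\dots,6$ the valuations are $-4,-5,-20,-23,-8,-9$. The drops are $1,15,3,-15,1$. The first and the last reveal the exponent $1$, and the third reveals the error in $y_4$. The other two are misleading. They occur where the dominant contribution changes. $\Box$
\end{example}

\subsection{Observation 2: Changing the sampling functionals}

A sample that is found to be wrong has to be left out. This is impossible within \eqref{filter}, which needs consecutive samples. Following \cite{SP19}, we give up the shift structure. If $i_1<i_2<\dots$ are the positions that we keep, we take
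\[
F_k(\by):=\det\big(y_{i_{k+a}},\ \omega^{e_1i_{k+a}},\ \dots,\ \omega^{e_mi_{k+a}}\big)_{a=0}^{m}.
\]
If no sample is left out, $F_k(\by)$ is a nonzero multiple of $z_k$. In general, $F_k$ annihilates the terms in $J$ as well as the errors at the omitted positions. We will see that Observation 1 survives this change.

\section{The Prony method with erroneous samples}\label{sec:method}

\subsection{Staircase matrices}

Let $K$ be a field with a valuation $v:K\to\mathbb Z\cup\{\infty\}$. Thus $v(x)=\infty$ only for $x=0$, $v(xy)=v(x)+v(y)$, and $v(x+y)\ge\min\{v(x),v(y)\}$. If exactly one summand of a finite sum has the smallest valuation, then the sum has this valuation.

\begin{definition}[Staircase matrix]\label{def:stair}
Let $Q\in K^{N\times D}$ and $w(i,e):=v(Q_{ie})$. Let $h:\{1,\dots,N\}\to\{1,\dots,D\}$ be nondecreasing. We call $Q$ a \emph{staircase matrix with profile $h$} if $Q_{ie}\ne0$ exactly for $e\le h(i)$, and if for all $i<i'$
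\begin{equation}\label{monge}
e\mapsto w(i',e)-w(i,e)\quad\text{is strictly decreasing on }\{1,\dots,h(i)\}.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:minor}
Let $Q$ be a staircase matrix.

(a) The minor with rows $i_1<\dots<i_m$ and columns $e_1<\dots<e_m$ has the valuation $\sum_{b=1}^m w(i_b,e_b)$.

(b) If $\bc\in K^D$ has at most $M$ nonzero entries, and one of them is among the first $h(1)$, then $Q\bc$ has at most $M-1$ zero entries.
\end{lemma}

\begin{proof}
(a) Consider a nonzero term in the Leibniz expansion that matches rows $i<i'$ with columns $e'>e$, in this order. Then $e'\le h(i)$. By \eqref{monge}, exchanging the two columns gives a nonzero term of strictly smaller valuation. Hence either all terms vanish, or the diagonal term is the only one of smallest valuation.

(b) For each $i$ the minimum of $v(c_e)+w(i,e)$ is finite. Let $e^-(i)$ and $e^+(i)$ be the smallest and the largest minimizer. By \eqref{monge} we have $e^-(i+1)\ge e^+(i)$. If $(Q\bc)_i=0$, then $e^-(i)<e^+(i)$, and this can happen at most $M-1$ times.
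\end{proof}

Our task is to recover $\bc$ from
\begin{equation}\label{data}
\by=Q\bc+\boldsymbol\varepsilon=\sum_{e=1}^Dc_e\,Q_e+\sum_{i=1}^N\varepsilon_i\,\delta_i,
\end{equation}
where $\bc$ has at most $M$ and $\boldsymbol\varepsilon$ has at most $E$ nonzero entries. Here $Q_e$ is the $e$-th column of $Q$ and $\delta_i$ is the $i$-th unit vector. We call the $Q_e$ \emph{column atoms} and the $\delta_i$ \emph{row atoms}, and we distinguish atoms by their type and index. An atom $\xi$ is \emph{true} if its coefficient $x_\xi$ in \eqref{data} is nonzero, and \emph{false} otherwise.

\subsection{The sampling functionals}

Fix a set $J=\{e_1<\dots<e_m\}$ of columns and a set $H$ of rows. The corresponding atoms are called \emph{erased}. They need not be true. Let $i_1<i_2<\dots$ be the rows outside $H$, and assume that $R:=N-|H|-|J|\ge1$.

For $k=1,\dots,R$ let $\mu_k$ be the smallest integer $\mu\ge0$ with
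\[
\#\{e\in J: e\le h(i_{k+\mu})\}\le\mu .
\]
Since $\mu=m$ has this property, $\mu_k\le m$. If $h$ is constant and equal to $D$, then $\mu_k=m$. We put
\[
I_k:=\{i_k,\dots,i_{k+\mu_k}\},\qquad J_k:=\{e_1,\dots,e_{\mu_k}\},\qquad h_k:=h(i_{k+\mu_k}).
\]
The minimality of $\mu_k$ gives
\begin{equation}\label{mu}
e_b\le h(i_{k+b-1})\quad(1\le b\le\mu_k),\qquad J_k=\{e\in J: e\le h_k\}.
\end{equation}
Since $h$ is nondecreasing, so are $\mu_k$ and $h_k$. The sampling functionals are
\begin{equation}\label{Fk}
F_k(\by):=\det\big(\by_{I_k}\ \big|\ Q_{I_k,J_k}\big),\qquad k=1,\dots,R.
\end{equation}

An atom that is not erased is called \emph{active at $k$} if it is $Q_e$ with $e\le h_k$, or $\delta_{i_r}$ with $k\le r\le k+\mu_k$. Each atom is active on an interval of indices. A column atom that is active at $k$ stays active up to $R$.

\begin{lemma}\label{lem:slope}
(a) We have $F_k(\xi)\ne0$ if and only if $\xi$ is active at $k$.

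(b) For $k<R$ there is a strictly decreasing function $\Delta_k$ on $\{1,\dots,h_k\}$ with the following property. If $\xi$ is active at $k$ and at $k+1$, then
\begin{equation}\label{slope}
v(F_{k+1}\xi)-v(F_k\xi)=
\begin{cases}
\Delta_k(e)&\text{if }\xi=Q_e,\\
\Delta_k(e_{r-k})&\text{if }\xi=\delta_{i_r}.
\end{cases}
\end{equation}
In particular, different atoms have different increments \eqref{slope}.
\end{lemma}

\begin{proof}
The functional $F_k$ vanishes on row atoms outside $I_k$, on the columns in $J_k$, and on the columns with $e>h_k$. By \eqref{mu}, these are all atoms that are not active at $k$.

For $0\le a\le\mu_k$ define
\[
\kappa_k(a):=\sum_{b=1}^{a}w(i_{k+b-1},e_b)+\sum_{b=a+1}^{\mu_k}w(i_{k+b},e_b),
\]
which is finite by \eqref{mu}. Let $G_a$ be the set of integers $e$ with $e_a\le e\le e_{a+1}$, where the lower limit is replaced by $1$ if $a=0$ and the upper limit by $h_k$ if $a=\mu_k$. These sets cover $\{1,\dots,h_k\}$. By \eqref{mu}, every $e\in G_a$ satisfies $e\le h(i_{k+a})$. Lemma \ref{lem:minor}(a) gives
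\[
v(F_k\delta_{i_{k+a}})=\kappa_k(a),\qquad v(F_kQ_e)=\kappa_k(a)+w(i_{k+a},e)\quad(e\in G_a\setminus J).
\]
These values are finite, which proves (a).

For (b), put $d_r(e):=w(i_{r+1},e)-w(i_r,e)$ and $\sigma_a:=\kappa_{k+1}(a)-\kappa_k(a)$ for $0\le a\le\mu_k$. A column atom with $e\in G_a$ has the increment $\sigma_a+d_{k+a}(e)$. For $1\le a\le\mu_k$ the definition of $\kappa$ gives
\[
\kappa_k(a-1)-\kappa_k(a)=d_{k+a-1}(e_a),\qquad \kappa_{k+1}(a-1)-\kappa_{k+1}(a)=d_{k+a}(e_a).
\]
Therefore the increment of $\delta_{i_{k+a}}$ is
\[
\kappa_{k+1}(a-1)-\kappa_k(a)=\sigma_{a-1}+d_{k+a-1}(e_a)=\sigma_a+d_{k+a}(e_a).
\]
Thus the definitions $\Delta_k(e):=\sigma_a+d_{k+a}(e)$ for $e\in G_a$ agree at the common endpoints of the $G_a$, and \eqref{slope} holds. By \eqref{monge}, $\Delta_k$ is strictly decreasing on each $G_a$, and hence everywhere. Finally, active column atoms have $e\notin J$, while the row atoms in \eqref{slope} correspond to distinct elements of $J$.
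\end{proof}

\begin{definition}[Vote]
Let $k<R$, and assume that $F_k(\by)$ and $F_{k+1}(\by)$ are nonzero. The index $k$ \emph{votes} for the atom $\xi$ if $\xi$ is active at $k$ and $k+1$ and
\[
v(F_{k+1}\xi)-v(F_k\xi)=v(F_{k+1}\by)-v(F_k\by).
\]
\end{definition}

By Lemma \ref{lem:slope}, each index casts at most one vote.

\subsection{Most votes are correct}

We call an index $k\le R$ \emph{silent} if no true atom is active at $k$.

\begin{lemma}\label{lem:votes}
Assume that $M'$ true column atoms and $E'$ true row atoms are not erased, and that no index is silent. Then at least $R-2M'-4E'$ indices vote for a true atom.
\end{lemma}

\begin{proof}
Let $X$ be the set of true atoms that are not erased. For $\xi\in X$ put $\phi_\xi(k):=v(x_\xi)+v(F_k\xi)$. This is finite exactly where $\xi$ is active, and $F_k(\by)=\sum_{\xi\in X}x_\xi F_k(\xi)$.

We first compare two atoms of $X$. Let $\rho=\delta_{i_r}$ and $\xi\ne\rho$. We claim that, on the interval where $\rho$ is active, $\psi:=\phi_\rho-\phi_\xi$ is nonincreasing up to some index and nondecreasing afterwards. The value $-\infty$ is allowed. By \eqref{slope} we have the following cases.
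\begin{itemize}
\item Let $\xi=\delta_{i_{r'}}$ with $r'<r$. Then $\psi$ is finite and decreasing for $k\le r'$, and equals $-\infty$ afterwards.
\item Let $\xi=\delta_{i_{r'}}$ with $r'>r$. Then $\psi=-\infty$ until $\xi$ becomes active, and $\psi$ increases from there on.
\item Let $\xi=Q_e$ be active at the first index $k_0$ of the interval. Then $\psi$ is finite, with increments $\Delta_k(e_{r-k})-\Delta_k(e)$. Since $e_{r-k}$ decreases with $k$, these are first negative and then positive.
\item Let $\xi=Q_e$ not be active at $k_0$. Then $e_{r-k}\le h_{k_0}<e$ for all steps $k\to k+1$ in the interval. Hence $\psi=-\infty$ until $\xi$ becomes active, and $\psi$ increases from there on.
\end{itemize}
Similarly, for two column atoms, $\phi_{Q_e}-\phi_{Q_{e'}}$ is monotone where $Q_e$ is active. It decreases if $e'<e$. If $e'>e$, it equals $-\infty$ until $Q_{e'}$ becomes active and then increases.

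It follows that the following sets are intervals, possibly empty. For each row atom $\rho\in X$ and each column atom $\xi\in X$ we take
\begin{align*}
A_\rho&:=\{k:\ \rho\text{ active},\ \phi_\rho(k)\le\phi_\eta(k)\text{ for all }\eta\in X\},\\
A_\rho^\circ&:=\{k:\ \rho\text{ active},\ \phi_\rho(k)<\phi_\eta(k)\text{ for all }\eta\in X\setminus\{\rho\}\},\\
A_\xi&:=\{k:\ \xi\text{ active},\ \phi_\xi(k)\le\phi_\eta(k)\text{ for all column atoms }\eta\in X\}.
\end{align*}
Call $k<R$ a \emph{boundary index} if one of these $M'+2E'$ intervals contains exactly one of $k$ and $k+1$. The index $1$ is not silent, so it lies in one of the intervals. Hence there are at most $2M'+4E'-1$ boundary indices.

Let $k<R$ not be a boundary index. The minimum of the $\phi_\eta$ is finite at $k$ and at $k+1$. By Lemma \ref{lem:slope}(b), two different atoms cannot both be minimizers at both indices. We show that one atom is the unique minimizer at both.

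If no row atom is a minimizer at $k$ or $k+1$, then the intervals $A_\xi$ show that the minimizers at $k$ and at $k+1$ are the same. So there is only one.

Otherwise some row atom $\rho$ is a minimizer at one of the indices, and by $A_\rho$ at both. Suppose that it is not the unique minimizer at one of them. By $A_\rho^\circ$, there are then minimizers $\eta\ne\rho$ at $k$ and $\eta'\ne\rho$ at $k+1$. If $\eta$ or $\eta'$ is a row atom, it is a minimizer at both indices. If both are column atoms, then $k+1\in A_\eta$ gives $\phi_\eta(k+1)\le\phi_{\eta'}(k+1)$, so $\eta$ is a minimizer at both indices. Each case is a contradiction.

For the unique minimizer $\eta$ we have $v(F_k\by)=\phi_\eta(k)$ and $v(F_{k+1}\by)=\phi_\eta(k+1)$. Hence $k$ votes for $\eta$. The number of such indices is at least $(R-1)-(2M'+4E'-1)$.
\end{proof}

\subsection{The reconstruction method}

\begin{theorem}[Prony method with erroneous samples]\label{th:main}
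Let $Q\in K^{N\times D}$ be a staircase matrix with profile $h$. Let $\by$ be as in \eqref{data}, with $M+E\ge1$ and
\[
N\ge4M+7E.
\]
Then one can compute a list of at most $N^2$ vectors that contains $(c_1,\dots,c_p,0,\dots,0)$ for some $p\ge h(1)$. The computation is deterministic and takes $\mathrm{poly}(N,D)$ field operations and evaluations of $v$.
\end{theorem}

\begin{proof}
We proceed in rounds, starting with $J=H=\emptyset$. In each round we solve, for $k=1,\dots,R$, the square system
\begin{equation}\label{cand}
Q_{I_k\setminus\{i_k\},J_k}\,\hat{\bc}=\by_{I_k\setminus\{i_k\}},
\end{equation}
extend the solution by zeros, and add it to the list. The determinant has the finite valuation $\kappa_k(0)$. If $k$ is silent, then all true columns $e\le h_k$ belong to $J_k$, and the samples in $I_k$ are correct. The solution is then $(c_1,\dots,c_{h_k},0,\dots,0)$, and $h_k\ge h(1)$. It therefore suffices to reach a round with a silent index.

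Each round ends by erasing one atom, chosen as follows. Every atom has a credit $\gamma_\xi$, which is initially $0$. Let $V_\xi$ be the number of votes for $\xi$ in the current round. We put
\begin{equation}\label{tau}
\tau:=\min_{V_\xi>0}\frac{1-\gamma_\xi}{V_\xi},
\end{equation}
add $\tau V_\xi$ to each credit, and erase one atom attaining the minimum. Credits never exceed $1$, and erased atoms have credit $1$. We stop if $R=0$ or if no vote is cast, so there are at most $N$ rounds.

Suppose that no round has a silent index. Put $b:=2M+4E$ and $u:=2M+3E\ge1$, so that $N\ge b+u$. Erasing a false atom lowers $R-2M'-4E'$ by one, while erasing a true atom raises it. As long as exactly $g<u$ false atoms have been erased, we thus have
\[
R-2M'-4E'\ge u-g\ge1 .
\]
By Lemma \ref{lem:votes}, the next round takes place and casts at least $u-g$ votes for true atoms. It casts fewer than $2M'+4E'\le b$ votes for false atoms. Hence the procedure cannot stop before $u$ false atoms have been erased.

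For $0\le g<u$, let $\tau_g$ be the sum of the numbers \eqref{tau} over the rounds that begin with exactly $g$ false atoms erased. When the $j$-th false atom is erased, the false atoms have total credit at least $j$. Therefore
\[
b\,(\tau_0+\dots+\tau_{j-1})\ge j,\qquad j=1,\dots,u.
\]
The true atoms have total credit at most $M+E$. Consequently
\[
M+E\ \ge\ \sum_{g=0}^{u-1}(u-g)\,\tau_g\ =\ \sum_{j=1}^{u}(\tau_0+\dots+\tau_{j-1})\ \ge\ \frac{u(u+1)}{2b}.
\]
This contradicts $u^2\ge(2M+4E)(2M+2E)=2b(M+E)$.
\end{proof}

We summarize the procedure of the proof.

\begin{algorithm}\label{alg}\ \\
\textbf{Input}: A staircase matrix $Q$ and the samples $\by$.

\noindent Start with $J=H=\emptyset$ and zero credits. While $R\ge1$, repeat:
\begin{itemize}
\item Add the solutions of \eqref{cand}, $k=1,\dots,R$, to the list.
\item Evaluate the functionals \eqref{Fk} and count the votes. Stop if there are none.
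\item Raise the credits by $\tau V_\xi$, and erase one atom attaining the minimum in \eqref{tau}.
\end{itemize}
\textbf{Output}: The list of candidates.
\end{algorithm}

\begin{corollary}\label{cor:unique}
Let $Q$ be a staircase matrix and let $\by$ be as in \eqref{data}.

(a) If $h(1)=D$ and $N\ge4M+7E$, then $\bc$ can be computed from $\by$.

(b) If $N\ge6M+9E$, then $c_1,\dots,c_{h(1)}$ can be computed from $\by$.

\noindent For $K=\mathbb Q$ with the $2$-adic valuation, and for $K=\mathbb F_2(t)$ with the order of vanishing at $t=0$, the running time is polynomial in the bit length of $Q$ and $\by$.
\end{corollary}

\begin{proof}
We may assume $M\ge1$. Let $L:=2M+2E$. Apply Algorithm \ref{alg} to all rows in case (a), and to the rows $L+1,\dots,N$ in case (b). In both cases the list contains a truncation of $\bc$ at some $p\ge h(L)$.

Select a candidate $\hat\bc$ with at most $M$ nonzero entries such that $Q\hat\bc$ differs from $\by$ in at most $E$ of the first $L$ rows. The truncation of $\bc$ qualifies. For any qualifying candidate, $\bc-\hat\bc$ has at most $2M$ nonzero entries, and $Q(\bc-\hat\bc)$ has at least $L-2E=2M$ zero entries. By Lemma \ref{lem:minor}(b), the first $h(1)$ entries of $\bc-\hat\bc$ vanish.

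The values of the functionals are minors of $(\by\,|\,Q)$, and the entries of the candidates are quotients of minors. Over both fields they can be computed in polynomial time. The common denominator of the credits grows by a factor of at most $N$ per round.
\end{proof}

\begin{remark}
Matrices whose minors are nonzero because one term of the Leibniz expansion dominates are known in coding theory, see \cite{ANP13}, and \cite{GS17} for erasure codes based on shifts. Lemma \ref{lem:minor} is of this known type. The count in Lemma \ref{lem:votes} is a lower envelope argument in the spirit of Davenport and Schinzel \cite{DS65}, and the credits resemble the weight reduction in \cite{BE81}. The new points are Lemma \ref{lem:slope} and its use to locate terms and errors.
\end{remark}

\section{Application to sparse polynomial interpolation}\label{sec:interp}

Let $P_e(x)=\sum_{j=0}^ep_{ej}x^j\in\mathbb Q[x]$ with $p_{ee}\ne0$ for $e=0,\dots,D$, and let $v$ be the $2$-adic valuation. Choose an integer $a\ge0$ with $v(p_{ej})\ge v(p_{ee})-a$ for all $j<e\le D$. For monomials we can take $a=0$. In general the smallest such $a$ is at most twice the largest bit length of the coefficients.

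\begin{theorem}\label{th:interp}
Let $f$ be as in \eqref{model} with rational coefficients, and let $N\ge4M+7E$. Suppose that we are given the values
\[
f(2^{-a-i}),\qquad i=1,\dots,N,
\]
of which at most $E$ have been replaced by arbitrary rational numbers. Then $f$ can be computed deterministically, in time polynomial in $a$, $D$ and the bit length of the data and of the basis. If $M\ge1$ and $D+1\ge2M$, no set of fewer than $2M+2E$ points allows such a recovery.
\end{theorem}

\begin{proof}
Let $x_i:=2^{-a-i}$ and $Q_{ie}:=P_e(x_i)$, with columns numbered from $0$. For $j<e$ we have
\[
v(p_{ej}x_i^j)-v(p_{ee}x_i^e)\ge-a+(e-j)(a+i)>0 .
\]
Hence $w(i,e)=v(p_{ee})-e(a+i)$, and $w(i',e)-w(i,e)=-e(i'-i)$. So $Q$ is a staircase matrix without zero entries, and Corollary \ref{cor:unique}(a) applies.

Now take any set of fewer than $2M+2E$ points. By linear algebra, some nonzero combination of $P_0,\dots,P_{2M-1}$ vanishes at all but at most $2E$ of them. Write it as $f-g$, where $f$ and $g$ have at most $M$ terms each. Then one data vector is within $E$ errors of both $f$ and $g$.
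\end{proof}

\begin{example}
The theorem covers the Chebyshev, Legendre, Hermite and Laguerre bases with the same number of samples. It uses function values only, and no recurrence or differential equation of the basis. For monomials and $M=E=100$ it needs $1100$ samples, compared with $13500$ in \cite{KY21}. $\Box$
\end{example}

\begin{remark}
The sample points do not depend on the size of the coefficients $c_e$ or of the errors. The method does need exact data and a nontrivial valuation. Unlike the algorithms in \cite{CKP12,KP14,KY21}, it therefore does not work over finite fields. We do not know whether exactly $2M+2E$ samples can be decoded in polynomial time.
\end{remark}

\section{Application to tree codes}\label{sec:tree}

\subsection{Tree codes and their decoding}

A map $\mathcal C:\{0,1\}^n\to\Sigma^n$ is \emph{causal} if $\mathcal C(x)_j$ depends only on $x_1,\dots,x_j$. It is a \emph{tree code with distance $\delta$} if the following holds. Whenever $x$ and $x'$ first differ at position $j$, their codewords differ in at least $\delta\ell$ of the positions $j,\dots,j+\ell-1$, for every $\ell\le n-j+1$.

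\begin{definition}\label{def:dec}
An algorithm \emph{decodes $\mathcal C$ from a fraction $\epsilon$ of errors} if it solves the following task for all $x$, $j$ and $\ell\le n-j+1$. It is given $x_1,\dots,x_{j-1}$ and the symbols of $\mathcal C(x)$ at the positions $j,\dots,j+\ell-1$, of which at most $\epsilon\ell$ are wrong. It returns $x_j$.
\end{definition}

A causal map with such a decoder is a tree code with distance $\epsilon$, since otherwise one input to the decoder would require two different answers. Repeated decoding recovers $x_1,\dots,x_p$ from the first $p$ received symbols, provided that every interval ending at $p$ contains at most a fraction $\epsilon$ of errors.

If there are $E$ errors in total, this condition fails for at most $E/\epsilon$ values of $p$. Indeed, working from right to left, we can cover these values by disjoint intervals in which the fraction of errors exceeds $\epsilon$.

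\begin{theorem}\label{th:tree}
There is an absolute constant $\epsilon_0>0$ with the following property. For all integers $n\ge4$ and $1\le q\le\log_2n$ there is a causal map $\mathcal C:\{0,1\}^n\to\Sigma^n$ with
\[
\log_2|\Sigma|=O\Big(1+\frac{\log\log n}{q}\Big)
\]
that can be decoded from a fraction $\epsilon_0/q^4$ of errors. Encoding and decoding are deterministic and take time $n^{O(1)}$, uniformly in $q$.
\end{theorem}

For each $\eta>0$, a large constant $q$ gives an alphabet of size $O((\log n)^\eta)$ and a constant fraction of errors. The choice $q=\lceil\log_2\log_2n\rceil$ gives an alphabet of constant size and a fraction $\Omega((\log\log n)^{-4})$.

\subsection{Two auxiliary block codes}

We use the existence of asymptotically good binary codes with polynomial-time encoding and decoding \cite{Jus72,Spi96} in the following form. There are constants $C_0\in\mathbb N$ and $0<\gamma\le1/8$ such that, for every $s$, a string of $10s$ bits can be encoded into $s$ symbols of $C_0$ bits each and recovered from any $\gamma s$ wrong symbols, in deterministic time $s^{O(1)}$. The second tool is a standard concatenation argument.

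\begin{lemma}\label{lem:sketch}
Let $T\ge\max\{q,4\}$. Every $z\in\{0,1\}^T$ has a sketch of at most $8T/q$ bits such that $z$ can be recovered from the sketch and any word that differs from $z$ in at most $T/(8q^3)$ bits. Sketching and recovery take deterministic time $\mathrm{poly}(T,2^q)$.
\end{lemma}

\begin{proof}
Let $b:=\max\{q,\lceil\log_2T\rceil\}$. Pad $z$ and cut it into $g:=\lceil T/b\rceil$ pieces $\zeta_1,\dots,\zeta_g\in\mathbb F_{2^b}$. Then $gb\le2T$ and $g<2^b$.

Colour $\{0,1\}^b$ greedily so that different words at distance at most $b/(4q^2)$ get different colours. The binary entropy function is at most $2\sqrt x$ at $x$, so at most $2^{b/q}$ colours are needed. The sketch consists of the colours of the pieces and of the sums $\sum_j\zeta_j\alpha_j^a$ for $0\le a<2\lfloor g/q\rfloor$. Here the $\alpha_j$ are fixed distinct nonzero field elements. The length of the sketch is at most $4gb/q\le8T/q$.

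A piece with at most $b/(8q^2)$ wrong bits is restored from its colour by exhaustive search. At most $T/(qb)\le g/q$ pieces remain wrong. They are corrected from the sums by the classical Prony method, that is, by Reed--Solomon syndrome decoding.
\end{proof}

\subsection{Construction and decoding}

\begin{proof}[Proof of Theorem \ref{th:tree}]
\emph{Levels.} Let $a_0:=4$ and $a_{\nu+1}:=\lfloor3a_\nu/2\rfloor-1$. Then $a_{\nu+1}-3\ge\frac32(a_\nu-3)$, so $a_\nu\ge(3/2)^\nu$. Put
\[
\Lambda_\nu:=2^{a_\nu},\qquad s_\nu:=(q\Lambda_\nu)^2,\qquad T_\nu:=qs_\nu .
\]
We have $4T_{\nu+1}\le\Lambda_\nu T_\nu$. Hence the intervals $[4T_\nu,\Lambda_\nu T_\nu]$ cover all integers $\ell\ge4T_0=1024q^3$. We use the $O(\log\log n)$ levels $\nu$ with $T_\nu\le n$.

\emph{Encoding.} Fix a level and omit the index $\nu$ from $\Lambda$, $s$ and $T$. Cut $x$ into words $z_1,z_2,\dots$ of $s$ bits. We read them as polynomials in $\mathbb F_2[t]$ of degree less than $s$, and put $z_e:=0$ for $e\le0$. The $i$-th \emph{period} consists of the positions $(i-1)T+1,\dots,iT$ and contains the $q$ words $z_{q(i-1)+1},\dots,z_{qi}$. Its check word is
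\begin{equation}\label{check}
u_i:=\sum_{a=0}^{q\Lambda-1}t^{a^2}\,z_{qi-a},
\end{equation}
which has degree less than $2s$.

The check word and the sketch of period $i$ from Lemma \ref{lem:sketch} have at most $10s$ bits together. We encode them into $s$ symbols of $C_0$ bits. These symbols are placed at the $s$ positions of period $i+1$ that are congruent to $\nu$ modulo $q$. Positions beyond $n$ are dropped, and the corresponding positions of the first period receive zeros.

The symbol $\mathcal C(x)_j$ consists of $x_j$ and of the $C_0$ bits contributed by each level $\nu\equiv j\pmod q$. This map is causal and has the stated alphabet size.

\emph{Removing the block codes.} Let $\epsilon:=\gamma/(128q^4)$, and consider the task of Definition \ref{def:dec}. If $\ell<1024q^3$, then $\epsilon\ell<1$, and $x_j$ is read from the first received symbol.

Otherwise choose a level with $4T\le\ell\le\Lambda T$. Let $i_0$ be the period containing $j$, and let $m:=\lfloor(j+\ell-1)/T\rfloor-i_0$. Then
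\[
\frac{\ell}{2T}\le\frac\ell T-2\le m<\Lambda .
\]
The periods $i_0+1,\dots,i_0+m$ lie in the received interval. Each input bit of period $i_0$ is either given or lies in that interval.

For $i=i_0,\dots,i_0+m-1$ we decode the block code in period $i+1$. We then apply the resulting sketch to the received input bits of period $i$. This gives estimates $\tilde u_i$ and $\tilde z_{q(i-1)+1},\dots,\tilde z_{qi}$, which we set to zero if a decoder fails.

The estimates for period $i$ are correct if each of the periods $i$ and $i+1$ contains at most $\theta:=\gamma s/q^2$ errors, because $\theta\le\gamma s$ and $\theta\le T/(8q^3)$. Thus the number of periods with wrong estimates is at most
\[
\frac{2\epsilon\ell}{\theta}=\frac{\ell}{64qT}\le\frac{m}{32q}.
\]
Let $\beta:=\lfloor m/(32q)\rfloor$.

\emph{The Prony step.} For the words before period $i_0$, which are given, put $\tilde z_e:=z_e$. We compute
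\[
y_i:=\tilde u_i-\sum_{a=0}^{q\Lambda-1}t^{a^2}\,\tilde z_{qi-a}.
\]
Now renumber periods and words so that $i_0=1$. With $c_e:=z_e-\tilde z_e$ and $\varepsilon_i:=\tilde u_i-u_i$, equation \eqref{check} and $m<\Lambda$ give
\[
y_i=\sum_{e=1}^{qi}t^{(qi-e)^2}c_e+\varepsilon_i,\qquad i=1,\dots,m.
\]
This is \eqref{data} over $K=\mathbb F_2(t)$, with $M=q\beta$ and $E=\beta$. The matrix has the profile $h(i)=qi$. For $i<i'$ the difference
\[
w(i',e)-w(i,e)=q(i'-i)\big(q(i+i')-2e\big)
\]
is strictly decreasing in $e$, so it is a staircase matrix. Since $6M+9E\le15q\beta\le m$, Corollary \ref{cor:unique}(b) yields $c_1,\dots,c_q$. We obtain all words of period $i_0$, and in particular $x_j$.

All dimensions and degrees are polynomial in $n$, and $2^q\le n$. The theorem follows with $\epsilon_0=\gamma/128$.
\end{proof}

\begin{remark}
1. The link between tree codes and triangular matrices with nonvanishing minors is due to Pudl\'ak \cite{Pud16}. The scheme of $O(\log\log n)$ levels comes from \cite{CHS18}, and the trade-off between alphabet size and distance follows the example of \cite{BCY22}. We have replaced the Pascal matrix of \cite{CHS18} by the matrix in \eqref{check}. Its entries are longer, which costs only a constant factor in the number of levels, and its valuations make Algorithm \ref{alg} applicable.

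2. Theorem \ref{th:tree} does not give a decoder for the codes of \cite{CHS18} themselves. Nor does it achieve a constant alphabet and a constant fraction of errors at the same time. For a constant alphabet, the fraction that we correct is smaller than the distance $\Omega((\log\log n)^{-2})$ obtained in \cite{BCY22} without a decoder.
\end{remark}

\small
\begin{thebibliography}{99}

\bibitem{ANP13}
P.~Almeida, D.~Napp, and R.~Pinto.
A new class of superregular matrices and MDP convolutional codes.
{\em Linear Algebra Appl.}, 439:2145--2157, 2013.

\bibitem{AK15}
A.~Arnold and E.L. Kaltofen.
Error-correcting sparse interpolation in the Chebyshev basis.
In {\em Proc. ISSAC}, 2015.

\bibitem{BE81}
R.~Bar-Yehuda and S.~Even.
A linear-time approximation algorithm for the weighted vertex cover problem.
{\em J. Algorithms}, 2:198--203, 1981.

\bibitem{BT88}
M.~Ben-Or and P.~Tiwari.
A deterministic algorithm for sparse multivariate polynomial interpolation.
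In {\em Proc. STOC}, 1988.

\bibitem{BCY22}
I.~Ben Yaacov, G.~Cohen, and T.~Yankovitz.
Explicit binary tree codes with sub-logarithmic size alphabet.
In {\em Proc. STOC}, 2022.

\bibitem{CHS18}
G.~Cohen, B.~Haeupler, and L.J. Schulman.
Explicit binary tree codes with polylogarithmic size alphabet.
In {\em Proc. STOC}, 2018.

\bibitem{CKP12}
M.T. Comer, E.L. Kaltofen, and C.~Pernet.
Sparse polynomial interpolation and Berlekamp/Massey algorithms that correct outlier errors in input values.
In {\em Proc. ISSAC}, 2012.

\bibitem{DS65}
H.~Davenport and A.~Schinzel.
A combinatorial problem connected with differential equations.
{\em Amer. J. Math.}, 87:684--694, 1965.

\bibitem{GS17}
X.~Gong and C.W. Sung.
Zigzag decodable codes: Linear-time erasure codes with applications to data storage.
{\em J. Comput. System Sci.}, 89:190--208, 2017.

\bibitem{Jus72}
J.~Justesen.
A class of constructive asymptotically good algebraic codes.
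{\em IEEE Trans. Inform. Theory}, 18:652--656, 1972.

\bibitem{KP14}
E.L. Kaltofen and C.~Pernet.
Sparse polynomial interpolation codes and their decoding beyond half the minimum distance.
In {\em Proc. ISSAC}, 2014.

\bibitem{KY21}
E.L. Kaltofen and Z.-H. Yang.
Sparse interpolation with errors in Chebyshev basis beyond redundant-block decoding.
{\em IEEE Trans. Inform. Theory}, 67:232--243, 2021.

\bibitem{NW20}
A.K. Narayanan and M.~Weidner.
On decoding Cohen--Haeupler--Schulman tree codes.
In {\em Proc. SODA}, 2020.

\bibitem{PP13}
T.~Peter and G.~Plonka.
A generalized Prony method for reconstruction of sparse sums of eigenfunctions of linear operators.
{\em Inverse Problems}, 29(2), 2013.

\bibitem{Pud16}
P.~Pudl\'ak.
Linear tree codes and the problem of explicit constructions.
{\em Linear Algebra Appl.}, 490:124--144, 2016.

\bibitem{Sch96}
L.J. Schulman.
Coding for interactive communication.
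{\em IEEE Trans. Inform. Theory}, 42:1745--1756, 1996.

\bibitem{Spi96}
D.A. Spielman.
Linear-time encodable and decodable error-correcting codes.
{\em IEEE Trans. Inform. Theory}, 42:1723--1731, 1996.

\bibitem{SP19}
K.~Stampfer and G.~Plonka.
The generalized operator based Prony method.
arXiv:1901.08778, 2019.

\end{thebibliography}

\end{document}
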